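\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{Diag}}
\newcommand{\col}{\operatorname{Col}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Bessmertny\u{\i} classes in three and four variables]
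{Bessmertny\u{\i} classes in three and four variables: regular
transfer-function realizations and matrix monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ball and Kaliuzhnyi-Verbovetskyi proved that a rational matrix function of
$d$ variables, homogeneous of degree one and with positive real part on the
right poly-halfplane, is a Schur complement of a pencil
$z_1A_1+\cdots+z_dA_d$ with $A_k\ge0$ exactly when it satisfies the
Herglotz--Agler operator inequality. We prove that this inequality is
redundant if and only if $d\le3$, which answers a question of
Bessmertny\u{\i}. For $d=3$ the representation exists for nonrational
operator-valued functions as well, and in the rational case the size of the
pencil and the ranks of all three coefficients can be minimized at once. The
main step is that every Schur function on the bidisk has a unitary
realization which is regular wherever the function continues through the
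torus with unitary values. For $d=4$ we give an explicit scalar
counterexample. The two constructions also settle the McCarthy Champagne
conjecture on matrix monotone functions: it is true in two variables and
false in three or more.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In his work on passive electrical networks, M.~F.~Bessmertny\u{\i} (see
\cite{Bes1}) was led to functions given by a \emph{long resolvent
representation}
\begin{equation}\label{eq:lr}
f(z)=A_{11}(z)-A_{12}(z)A_{22}(z)^{-1}A_{21}(z),
\end{equation}
in which
\begin{equation}\label{eq:pencil}
A(z)=\begin{bmatrix}A_{11}(z)&A_{12}(z)\\A_{21}(z)&A_{22}(z)\end{bmatrix}
=z_1A_1+\cdots+z_dA_d,\qquad A_k\ge0.
\end{equation}
The $A_k$ are bounded operators on a sum $\cU\oplus\cH$ of Hilbert spaces.
All Hilbert spaces below are complex and separable, and $L(\cU)$ is the
algebra of bounded operators on $\cU$. We write $\bD$, $\bT$, $\Pi$, $\bH$ for
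the open unit disk, the unit circle, and the open right and upper halfplanes.
We put $e=(1,\ldots,1)$ and $\Omega_d=\bigcup_{\lambda\in\bT}(\lambda\Pi)^d$.

Following \cite{K-V,BK-V}, let $\cB_d(\cU)$ be the class of functions
$f\colon\Omega_d\to L(\cU)$ of the form \eqref{eq:lr}--\eqref{eq:pencil}. It
is contained in the class $\cP_d(\cU)$ of holomorphic functions
$f\colon\Omega_d\to L(\cU)$ such that
\begin{equation}\label{eq:P}
f(\lambda z)=\lambda f(z)\ \ (\lambda\in\bC\setminus\{0\}),\qquad
\Re f(z)\ge0\ \ (z\in\Pi^d),\qquad f(\bar z)=f(z)^*.
\end{equation}
For $\cU=\bC^n$, the class $\cB_d^{n\times n}$ is obtained by requiring
$\dim\cH<\infty$, and $\cP_d^{n\times n}$ by requiring that $f$ be rational.
In $\bR\cB_d^{n\times n}$ the matrices $A_k$ are moreover real, and in
$\bR\cP_d^{n\times n}$ one has $f(\bar z)=\overline{f(z)}$.

Bessmertny\u{\i}'s question is whether the necessary conditions \eqref{eq:P}
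are sufficient. They are for $d\le2$. The case $d\ge3$ is listed as open in
\cite{K-V,BK-V}, and it also arises in the theory of composites \cite{SW}.
The known characterization involves a further condition: $f$ is a
\emph{Herglotz--Agler function} if $\Re f(R)\ge0$ for every commuting
$d$-tuple $R$ of strictly accretive operators. The equivalence of (1) and
(1$'$) below is from \cite{K-V}, and their equivalence with (0) is the main
theorem of Ball and Kaliuzhnyi-Verbovetskyi.

\begin{thm}[{\cite[Theorem 3.1]{BK-V}}]\label{thm:BKV}
For $f\in\cP_d^{n\times n}$, these conditions are equivalent:
\begin{itemize}
\item[(0)] $f\in\cB_d^{n\times n}$.
\item[(1)] $f\in\cB_d(\bC^n)$.
\item[(1$'$)] $f$ is a Herglotz--Agler function.
\end{itemize}
\end{thm}

We shall use two realization theorems. The \emph{Schur class} $\cS_d(\cU)$
consists of the holomorphic contraction-valued functions
$\cF\colon\bD^d\to L(\cU)$. A contraction
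$U=\left[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right]$ on
$\cX\oplus\cU$, with \emph{state space} $\cX=\cX_1\oplus\cdots\oplus\cX_d$, is
a \emph{realization} of $\cF$, and $\cF$ is its \emph{transfer function}, if
\begin{equation}\label{eq:tf}
\cF(\zeta)=D+C(I-P(\zeta)A)^{-1}P(\zeta)B,\qquad
P(\zeta)=\zeta_1P_1+\cdots+\zeta_dP_d.
\end{equation}
Here $P_k$ is the orthogonal projection onto $\cX_k$.

\begin{thm}[And\^o \cite{An}, Agler \cite{Ag}]\label{thm:Agler}
If $d\le2$, every function in $\cS_d(\cU)$ has a unitary realization.
\end{thm}

\begin{thm}[Kummert \cite{Kum}; see {\cite[Theorem 1.4]{Kn}}]\label{thm:Kum}
A rational inner function $\cF\in\cS_2(\bC^n)$ has a finite-dimensional
unitary realization in which $\dim\cX_1$ is the maximum, over $t\in\bT$, of
the least state dimension of a unitary realization of $\cF(\cdot,t)$, and
$\dim\cX_2$ is the corresponding maximum for $\cF(t,\cdot)$.
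\end{thm}

In one variable that least dimension is the degree of the determinant, a
finite Blaschke product. So Kummert's realization satisfies
\begin{equation}\label{eq:Kum}
\dim\cX_k\le\deg_{\zeta_k}\det\cF,\qquad k=1,2.
\end{equation}
The degree of a scalar rational function in a variable means the larger of
the degrees of its numerator and denominator in lowest terms.

In this paper we determine when condition (1$'$) can be removed from Theorem
\ref{thm:BKV}. For every $n\ge1$ and every $\cU\ne\{0\}$, \emph{each of the
equalities
\begin{equation}\label{eq:main}
\cB_d^{n\times n}=\cP_d^{n\times n},\qquad
\bR\cB_d^{n\times n}=\bR\cP_d^{n\times n},\qquad
\cB_d(\cU)=\cP_d(\cU)
\end{equation}
holds if and only if $d\le3$.} Section \ref{sec:three} treats $d=3$ and finds
the exact minimal size and ranks of the pencil in the rational case. Section
\ref{sec:four} treats $d\ge4$.

Two parts of this statement have precursors in the theory of hyperbolic
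polynomials. For scalar rational $f=p/q$ in three variables, with $p$ defining
a smooth curve, a representation follows from the construction of Plaumann and
Vinzant \cite{PV}. A counterexample in four variables can be extracted from
\cite{WW,KPV}; see Remark \ref{rem:Vamos} for the comparison with ours. On the
other hand, the preprint \cite{Bes2} asserts the second equality in
\eqref{eq:main} for all $d$, by way of a claim that the partial Wronskians of
such functions are always sums of squares. The example in Section
\ref{sec:four} contradicts both assertions.

The positive results come from Sections \ref{sec:Schur} and \ref{sec:Pick},
where we construct, for an arbitrary function in $\cS_2(\cU)$, a realization
with no superfluous singularities on $\bT^2$. For scalar rational inner
functions this property was obtained and used by Agler, McCarthy, and Young
\cite{AMY}. Bickel, Pascoe, and Tully-Doyle \cite{BPT} obtained it on sets
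$\bT\times J$ for scalar inner functions that extend continuously and
unimodularly to such a set; these functions are rational in one variable.

The aim of those two papers was matrix monotonicity. Call a holomorphic
$g\colon\bH^d\to L(\cU)$ a \emph{Pick function} if $\Im g\ge0$, and a
\emph{Pick--Agler function} if
\begin{equation}\label{eq:PA}
g(z)-g(w)^*=\sum_{k=1}^d(z_k-\bar w_k)\Phi_k(w,z),\qquad w,z\in\bH^d,
\end{equation}
with positive kernels $\Phi_k(w,z)=\phi_k(w)^*\phi_k(z)$. We say that $g$
\emph{continues across} an open set $E\subseteq\bR^d$ if it extends
holomorphically near each point of $E$, with selfadjoint values on $E$. A real
function $g$ on $E$ is \emph{globally matrix monotone} if
$g(S)\le g(\widetilde S)$ whenever $S$ and $\widetilde S$ are commuting
$d$-tuples of Hermitian matrices with joint spectra in $E$ and
$S_k\le\widetilde S_k$ for all $k$. The \emph{McCarthy Champagne conjecture}
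\cite{BPT} says that a scalar Pick--Agler function which continues across a
convex open set is globally matrix monotone there. It was proved in \cite{AMY}
for rational functions on rectangles in $\bR^2$, and in \cite{BPT} for the
class just described and for perspective functions. In Section
\ref{sec:mono} we prove it for $d=2$ and disprove it for every $d\ge3$.

\section{The Schur class on $\bD^2$}\label{sec:Schur}

For $\cF\in\cS_d(\cU)$, let $E(\cF)$ be the set of those $\tau\in\bT^d$ near
which $\cF$ extends holomorphically and takes unitary values on $\bT^d$. We do
not assume that $\cF$ is inner.

\begin{thm}\label{thm:reg}
Every $\cF\in\cS_2(\cU)$ has a unitary realization \eqref{eq:tf} such that,
for each $\tau\in\bT^2$, these conditions are equivalent:
\begin{itemize}
\item[(1)] $\tau\in E(\cF)$.
\item[(2)] $I-P(\tau)A$ is boundedly invertible.
\end{itemize}
If $\cF$ is a rational inner matrix function, the realization can be chosen to
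satisfy \eqref{eq:Kum} as well.
\end{thm}

Recall that a $2\times2$ block operator $M$ with an invertible diagonal block
is invertible exactly when the Schur complement of that block is. The inverse
of the Schur complement is then a diagonal block of $M^{-1}$. Applying this to
$M^{-1}$, we get
\begin{equation}\label{eq:corner}
M\text{ and }(M^{-1})_{22}\text{ invertible}\quad\Longrightarrow\quad
M_{11}\text{ invertible}.
\end{equation}
If $U$ is a contraction with one-variable transfer function
$S(\lambda)=D+\lambda C(I-\lambda A)^{-1}B$, the same rule gives
\begin{equation}\label{eq:res}
P_\cU(I-\lambda U)^{-1}|_\cU=(I-\lambda S(\lambda))^{-1},\qquad\lambda\in\bD.
\end{equation}
Such a $U$ is \emph{controllable} if the spaces $A^jB\cU$, $j\ge0$, span a
dense subspace of $\cX$.

The proof of Theorem \ref{thm:reg} rests on two lemmas. The first is a variant
of the classical link between the spectrum of a contraction and the
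continuation of its characteristic function \cite[Section VI.4]{SF}.

\begin{lem}\label{lem:one}
Let $U$ be a controllable contraction with transfer function $S\in\cS_1(\cU)$,
and let $t\in E(S)$. Then $U$ is unitary and $I-tA$ is invertible. If
$I-tS(t)$ is invertible, so is $I-tU$.
\end{lem}

\begin{proof}
Put $x(\lambda)=(I-\lambda A)^{-1}B$ and
$v(\lambda)=\col[\lambda x(\lambda),I]$, so that $Uv=\col[x,S]$. The
holomorphic function $\rho=(I-U^*U)^{1/2}v$ satisfies
\[
\rho^*\rho=I-S^*S-(1-|\lambda|^2)x^*x\le I-S^*S.
\]
It is therefore bounded and tends to zero along an arc of $\bT$, so $\rho=0$.
By controllability, the ranges of the $v(\lambda)$ span a dense subspace of
$\cX\oplus\cU$. Hence $U$ is an isometry.

Suppose that $I-tS(t)$ is invertible. Let $\mathsf E$ be the spectral measure
of a unitary extension of $U$. By \eqref{eq:res}, for $u\in\cU$,
\[
\int_\bT\frac{1+\lambda s}{1-\lambda s}\,d\langle\mathsf E(s)u,u\rangle
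=\big\langle(I+\lambda S(\lambda))(I-\lambda S(\lambda))^{-1}u,u\big\rangle.
\]
The right side continues, with purely imaginary values, across an open arc
$J\ni t$ that does not depend on $u$. Thus the measure vanishes on
$J^*=\{\bar s\colon s\in J\}$, that is, $\cU\subseteq\ker\mathsf E(J^*)$. By
controllability the spaces $U^j\cU$ span a dense subspace of $\cX\oplus\cU$,
so $\cX\oplus\cU\subseteq\ker\mathsf E(J^*)$. It follows that
$\|(I-rtU)^{-1}\|$ stays bounded as $r\uparrow1$. Hence $I-tU$ is invertible.

For the remaining assertions, replace $U$ by
$\diag[I,-S(t)^*]\,U\diag[tI,I]$. This contraction is controllable and has
transfer function $-S(t)^*S(t\lambda)$. So we may assume that $t=1$ and
$S(1)=-I$. Then $I-U$ is invertible by the last paragraph. The spectrum of a
nonunitary isometry is the closed disk, so $U$ is unitary. By \eqref{eq:res},
the $\cU$-block of $(I-U)^{-1}$ is $\frac12I$. Now \eqref{eq:corner} shows
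that $I-A$ is invertible.
\end{proof}

A contraction $U$ on $\cX_1\oplus\cX_2\oplus\cU$ can be read as a one-variable
realization, with state space $\cX_2$, of a function
\begin{equation}\label{eq:G}
\cG=\begin{bmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{bmatrix}
\in\cS_1(\cX_1\oplus\cU).
\end{equation}
Eliminate first $x_2$ and then $x_1$ from
$U\col[\lambda x_1,\mu x_2,u]=\col[x_1,x_2,y]$. This shows that the
two-variable transfer function of $U$ is
\begin{equation}\label{eq:nested}
\cF(\lambda,\mu)=\mathsf d(\mu)+\lambda\mathsf c(\mu)
(I-\lambda\mathsf a(\mu))^{-1}\mathsf b(\mu).
\end{equation}
The strong radial limits $\cG(t)$ exist for almost every $t\in\bT$.

\begin{lem}\label{lem:outer}
Every $\cF\in\cS_2(\cU)$ has a representation
\eqref{eq:G}--\eqref{eq:nested} in which $\cG(t)$ is controllable for almost
every $t\in\bT$.
\end{lem}

\begin{proof}
Theorem \ref{thm:Agler} gives a representation
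\eqref{eq:G}--\eqref{eq:nested} by some $\cG_0\in\cS_1(\cX_0\oplus\cU)$. Let
$\cM\subseteq H^2(\cX_0)$ be the closed span of the spaces
$\mathsf a_0^j\mathsf b_0H^2(\cU)$, $j\ge0$. It is shift invariant. By the
Beurling--Lax--Halmos theorem, $\cM=\Theta H^2(\cX_1)$ for some space $\cX_1$,
possibly zero, and some isometric multiplier $\Theta$.

Multiplication by $\cG_0$ leaves $\cM\oplus H^2(\cU)$ invariant. Under
$\Theta\oplus I$, its restriction corresponds to a contraction on
$H^2(\cX_1\oplus\cU)$ commuting with the shift, that is, to multiplication by
some $\cG\in\cS_1(\cX_1\oplus\cU)$. Its blocks satisfy
\[
\Theta\mathsf a=\mathsf a_0\Theta,\qquad\Theta\mathsf b=\mathsf b_0,\qquad
\mathsf c=\mathsf c_0\Theta,\qquad\mathsf d=\mathsf d_0.
\]
Hence $\mathsf c\mathsf a^j\mathsf b=\mathsf c_0\mathsf a_0^j\mathsf b_0$ for
all $j$, and \eqref{eq:nested} holds for $\cG$.

The span of the spaces $\mathsf a^j\mathsf bH^2(\cU)$ is dense in
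$H^2(\cX_1)$. So each vector of an orthonormal basis of $\cX_1$, viewed as a
constant function, is the limit in $L^2$ of a sequence from this span. A
subsequence converges almost everywhere. As the basis is countable, for almost
every $t$ all its vectors lie in the closed span of the spaces
$\mathsf a(t)^j\mathsf b(t)\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
(2)$\Rightarrow$(1) holds for any unitary realization. Indeed, \eqref{eq:tf}
then extends $\cF$ near $\tau$. With $x=(I-AP(\zeta))^{-1}B$ we have
\begin{equation}\label{eq:state}
U\col[P(\zeta)x,I]=\col[x,\cF(\zeta)],
\end{equation}
so $\cF(\zeta)$ is isometric for $\zeta\in\bT^2$ near $\tau$. The same argument
for $U^*$ shows that it is coisometric.

(1)$\Rightarrow$(2): If $E(\cF)$ is empty, Theorem \ref{thm:Agler} suffices.
Otherwise take $\cG$ from Lemma \ref{lem:outer}. We claim that
\begin{equation}\label{eq:claim}
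\tau\in E(\cF)\quad\Longrightarrow\quad\tau_2\in E(\cG)\ \text{ and }\
I-\tau_1\mathsf a(\tau_2)\text{ is invertible}.
\end{equation}
To prove this we may replace $\cF$ and $\cG$ by
\[
-\cF(\tau)^*\cF(\tau_1\lambda,\tau_2\mu)\quad\text{and}\quad
\diag[I,-\cF(\tau)^*]\,\cG(\tau_2\mu)\diag[\tau_1I,I].
\]
So let $\tau=(1,1)$ and $\cF(1,1)=-I$. Choose a small disk $O$ centered at $1$
and put $J=O\cap\bT$. We may assume that $\cF$ is holomorphic on $O\times O$
and unitary on $J\times J$, and that $I-\lambda\cF(\lambda,\mu)$ is invertible
on $O\times O$.

For almost every $t\in J$, the operator $\cG(t)$ is a controllable
contraction. Its transfer function at $\lambda\in\bD$ is the strong limit of
$\cF(\lambda,rt)$ as $r\uparrow1$, so it equals $\cF(\lambda,t)$ for
$\lambda\in O\cap\bD$. By Lemma \ref{lem:one}, $\cG(t)$ is unitary and its
spectrum misses $J^*=J$. Therefore $\Re(I-\cG(t))\ge\varepsilon I$ almost
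everywhere on $J$, where $\varepsilon>0$ depends only on $J$. On the rest of
the circle $\Re(I-\cG(t))\ge0$. The Poisson formula gives
\[
\Re(I-\cG(\mu))\ge\varepsilon\,\omega(\mu)I,\qquad\mu\in\bD,
\]
where $\omega(\mu)$ is the harmonic measure of $J$ at $\mu$.

Since $\omega(\mu)\to1$ as $\mu\to1$, the functions $(I-\cG)^{-1}$ and
$H=(I+\cG)(I-\cG)^{-1}$ are bounded in the part of $\bD$ near $1$. By the
resolvent identity, for almost every $t\in\bT$ near $1$ the strong radial
limit of $H$ is the skew-adjoint operator $(I+\cG(t))(I-\cG(t))^{-1}$. Define
$H(\mu)=-H(1/\bar\mu)^*$ outside the disk. Near $1$, each matrix element of
$H$ is bounded and has almost everywhere the same radial limit from both
sides. By Morera's theorem, $H$ extends holomorphically to a neighborhood of
$1$, with skew-adjoint values on $\bT$. From $\cG=(H-I)(H+I)^{-1}$ we see that
$1\in E(\cG)$ and that $I-\cG(1)=2(H(1)+I)^{-1}$ is invertible.

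Now apply \eqref{eq:res} to the contraction $\cG(r)$ with $\lambda=r$, and let
$r\uparrow1$. The $\cU$-block of $(I-\cG(1))^{-1}$ is thus
$(I-\cF(1,1))^{-1}=\frac12I$. By \eqref{eq:corner}, $I-\mathsf a(1)$ is
invertible. This proves \eqref{eq:claim}.

Return to the original $\cG$, which does not depend on $\tau$. Restricting a
unitary realization of $\cG$ to its controllable part, we get a controllable
realization $U$ of $\cG$, with state space $\cX_2$. By \eqref{eq:nested}, $U$
is a realization of $\cF$. Write $A=[A_{ij}]$ on $\cX_1\oplus\cX_2$, and let
$\tau\in E(\cF)$. By \eqref{eq:claim} and Lemma \ref{lem:one}, $U$ is unitary
and $I-\tau_2A_{22}$ is invertible. The Schur complement of this block in
$I-P(\tau)A$ is
\[
I-\tau_1A_{11}-\tau_1\tau_2A_{12}(I-\tau_2A_{22})^{-1}A_{21}
=I-\tau_1\mathsf a(\tau_2).
\]
It is invertible by \eqref{eq:claim}, and (2) follows.

For a rational inner matrix function, take instead the realization of Theorem
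\ref{thm:Kum}. Then $\det\cF=p_1/p_0$, where
\[
p_0=\det(I-P(\zeta)A),\qquad
p_1=\det\begin{bmatrix}I-P(\zeta)A&-P(\zeta)B\\C&D\end{bmatrix}.
\]
Both polynomials have degree at most $\dim\cX_k$ in $\zeta_k$. By
\eqref{eq:Kum} they are coprime, so they have finitely many common zeros. If
$\det\cF$ is holomorphic near $\tau$, every zero of $p_0$ near $\tau$ is a zero
of $p_1$. Since $p_0$ has no isolated zeros, $p_0(\tau)\ne0$.
\end{proof}

\begin{rem}
Realizing one variable at a time is Kummert's idea. Lemma \ref{lem:outer}
takes the place of the matrix Fej\'er--Riesz factorization in his argument
\cite{Kum,Kn}, and is akin to the extremal Agler decompositions of
\cite{BSV,BK}. The added step is \eqref{eq:claim}: a spectral gap for almost
every boundary slice yields norm bounds inside the disk, even when the slices
are neither rational nor inner.
\end{rem}

\section{Pick functions on $\bH^2$}\label{sec:Pick}

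We transfer Theorem \ref{thm:reg} to the halfplane. Cayley transforms of
realizations are used in a similar way in \cite{AMY,BK-V,BPT}.

\begin{thm}\label{thm:Pick}
Let $g\colon\bH^2\to L(\cU)$ be a Pick function that continues across an open
set $E\subseteq\bR^2$, and let $x^0\in E$. There exist a space
$\cX=\cX_1\oplus\cX_2$ and bounded operators $T=T^*$ on $\cX$ and
$V\colon\cU\to\cX$ such that, for every $z\in\bH^2\cup E$, the operator
$I-TP(z-x^0)$ is invertible and
\begin{equation}\label{eq:Pick}
g(z)=g(x^0)+V^*P(z-x^0)\big(I-TP(z-x^0)\big)^{-1}V.
\end{equation}
If $g$ is a rational matrix function, one can arrange that
\begin{equation}\label{eq:dim}
\dim\cX_k\le\deg_{z_k}\frac{\det(g-iI)}{\det(g+iI)},\qquad k=1,2.
\end{equation}
\end{thm}

\begin{proof}
After a translation, $x^0=0$. Put
\[
\zeta_k=\frac{1+iz_k}{1-iz_k},\qquad\cF(\zeta)=(g(z)-iI)(g(z)+iI)^{-1}.
\]
Then $\cF\in\cS_2(\cU)$, and $z\mapsto\zeta$ maps $E$ into $E(\cF)$. Take $U$
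from Theorem \ref{thm:reg}. If $g$ is a rational matrix function, it is
Hermitian at all its real regular points. Then $\cF$ is rational inner, and
\eqref{eq:Kum} becomes \eqref{eq:dim}.

Let $z\in\bH^2\cup E$. The block $I-AP(\zeta)$ of $I-U\diag[P(\zeta),I]$ is
invertible, and so is its Schur complement $I-\cF(\zeta)=2i(g(z)+iI)^{-1}$.
Hence $I-U\diag[P(\zeta),I]$ is invertible. Taking $z=0$, we may define the
bounded selfadjoint operator
\[
K=i(I-U)^{-1}(I+U)=\begin{bmatrix}T&V\\V^*&G\end{bmatrix}.
\]
With $Z=\diag[P(z),0]$ we have
\[
(I-U)(I-KZ)=(I-iZ)-U(I+iZ)=\big(I-U\diag[P(\zeta),I]\big)(I-iZ).
\]
So $I-KZ$ is invertible. It is block triangular with diagonal blocks $I-TP(z)$
and $I$, so $I-TP(z)$ is invertible.

Finally, apply the identity $K(I-U)=i(I+U)$ to $\col[P(\zeta)x,I]$, use
\eqref{eq:state}, and multiply on the right by $(g(z)+iI)/2i$. The result is
\[
K\begin{bmatrix}P(z)\phi\\I\end{bmatrix}=\begin{bmatrix}\phi\\g(z)\end{bmatrix},
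\qquad\phi=(I-iP(z))^{-1}x\,(g(z)+iI).
\]
Thus $\phi=(I-TP(z))^{-1}V$ and $g(z)=G+V^*P(z)\phi$. In particular $G=g(0)$.
\end{proof}

\section{Characterizations of the classes $\cB_3(\cU)$, $\cB_3^{n\times n}$,
and $\bR\cB_3^{n\times n}$}\label{sec:three}

\begin{thm}\label{thm:B3}
For a function $f\colon\Omega_3\to L(\cU)$, these conditions are equivalent:
\begin{itemize}
\item[(0)] $f\in\cB_3(\cU)$.
\item[(1)] $f\in\cP_3(\cU)$.
\item[(2)] $f$ has a representation \eqref{eq:lr}--\eqref{eq:pencil} with
$A_1+A_2+A_3=\diag[f(e),I_\cH]$.
\end{itemize}
\end{thm}

\begin{proof}
Only (1)$\Rightarrow$(2) needs proof. By homogeneity, $\Im f\ge0$ on $\bH^3$.
The set $\bH^2\times\{1\}$ lies in $\Omega_3$ and in the closure of $\bH^3$.
So $g(z_1,z_2)=f(z_1,z_2,1)$ is a Pick function. It continues across
$E=(0,\infty)^2$, and $g\ge0$ on $E$. Apply Theorem \ref{thm:Pick} with
$x^0=(1,1)$.

The points $(s,s)\in E$ show that $I-(s-1)T$ is invertible for all $s>0$.
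Hence $-I\le T\le0$. Let $\cH$ be the closure of the range of $T$, and let
$M\colon\cH\to\cX$ be the restriction of $(-T)^{1/2}$. Then $M$ is an injective
contraction and $MM^*=-T$. Define
\begin{equation}\label{eq:coef}
N=\begin{bmatrix}V&M\end{bmatrix},\quad A_k=N^*P_kN\ \ (k=1,2),\quad
A_3=\diag[f(e),I]-N^*N.
\end{equation}
These operators have the required sum, and $A_1,A_2\ge0$.

For $x\in E$ put $Y=P(x)-I$, so that $A(x,1)=\diag[f(e),I]+N^*YN$. Since
$I+MM^*Y=I-TY$ is invertible, so is $A_{22}(x,1)=I+M^*YM$. Its Schur complement
is
\begin{align*}
&f(e)+V^*\big(Y-YM(I+M^*YM)^{-1}M^*Y\big)V\\
&\qquad=f(e)+V^*Y(I+MM^*Y)^{-1}V=g(x).
\end{align*}
For $0<s<1$ we have $A_{22}(s,s,1)=I-(1-s)M^*M\ge sI$, and the Schur complement
$g(s,s)$ is positive semidefinite. Therefore $A(s,s,1)\ge0$. Letting
$s\downarrow0$ gives $A_3\ge0$.

As $A_{22}(e)=I$, we now have $\Re A_{22}(z)\ge(\min_k\Re z_k)I$ on $\Pi^3$. So
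$A_{22}(z)$ is invertible on $\Omega_3$. The right side of \eqref{eq:lr} is
holomorphic and homogeneous, and it agrees with $f$ on $E\times\{1\}$. It
therefore agrees with $f$ on $(0,\infty)^3$, and hence on $\Omega_3$.
\end{proof}

For a rational $n\times n$ matrix function $f$ that is homogeneous of degree
one, introduce an extra variable $z_0$ and write
\begin{equation}\label{eq:h}
\det(z_0I_n+f(z))=\frac{h(z_0,z)}{q(z)}
\end{equation}
with coprime homogeneous polynomials $h$ and $q$. If $n=1$ and $f=p/q$ in
lowest terms, then $h=z_0q+p$.

\begin{thm}\label{thm:rat}
For a rational $n\times n$ matrix function $f$ of three variables, homogeneous
of degree one, these conditions are equivalent:
\begin{itemize}
\item[(0)] $f\in\cB_3^{n\times n}$.
\item[(1)] $f\in\cP_3^{n\times n}$.
\item[(2)] $f$ has a representation \eqref{eq:lr}--\eqref{eq:pencil} with
\[
\dim\cH=\deg q,\qquad\rank A_k=\deg_{z_k}h\quad(k=1,2,3).
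\]
\end{itemize}
None of these four numbers can be smaller in any finite-dimensional
representation of $f$.
\end{thm}

\begin{proof}
Given any finite-dimensional representation, put
\[
\Delta(z_0,z)=\det\big(\diag[z_0I_n,0]+A(z)\big)
=\det A_{22}(z)\,\det(z_0I_n+f(z)).
\]
Since $h$ and $q$ are coprime, there is a nonzero homogeneous polynomial
$\kappa(z)$ with
\[
\Delta=\kappa h,\qquad\det A_{22}=\kappa q.
\]
Clearly $\deg_{z_k}\Delta\le\rank A_k$. The positive semidefinite matrices
$(A_k)_{22}$ have no common kernel, so $A_{22}(e)>0$, and therefore
$\diag[I_n,0]+A(e)>0$. The determinant of $\diag[I_n,0]+A(e)+tA_k$ thus has
degree exactly $\rank A_k$ in $t$. We conclude that
\begin{equation}\label{eq:count}
\dim\cH=\deg q+\deg\kappa,\qquad\rank A_k=\deg_{z_k}h+\deg_{z_k}\kappa.
\end{equation}
This proves the last assertion. It remains to prove (1)$\Rightarrow$(2).

Carry out the proof of Theorem \ref{thm:B3} with a space $\cX$ satisfying
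\eqref{eq:dim}. The quotient in \eqref{eq:dim} equals
$h(-i,z_1,z_2,1)/h(i,z_1,z_2,1)$. So \eqref{eq:coef} gives
\[
\rank A_k\le\dim\cX_k\le\deg_{z_k}h,\qquad k=1,2.
\]
By \eqref{eq:count}, $\kappa$ does not involve $z_1$ or $z_2$. It is therefore
a constant times a power of $z_3$. But $A_{22}(1,1,0)=M^*M$ is invertible,
since $M$ is injective and $\cH$ is finite-dimensional. Hence $\kappa$ is
constant, and \eqref{eq:count} gives (2).
\end{proof}

\begin{thm}\label{thm:real}
$\bR\cB_3^{n\times n}=\bR\cP_3^{n\times n}$. Each $f$ in this class is
represented by real symmetric matrices $A_k\ge0$ of size $n+2\deg q$, with $q$
as in \eqref{eq:h}.
\end{thm}

\begin{proof}
Let $f\in\bR\cP_3^{n\times n}$, and take the pencil from Theorem
\ref{thm:rat}(2), with $m=\deg q$. For $x\in(0,\infty)^3$ and $u\in\bR^n$,
\[
u^\top f(x)u=\min_{y\in\bC^m}\big\langle A(x)\col[u,y],\col[u,y]\big\rangle.
\]
Let $\widehat A_k\ge0$ be the real symmetric matrix of the quadratic form
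$\langle A_kv,v\rangle$ on $\bR^n\oplus\bC^m\cong\bR^{n+2m}$. The same minimum
is the quadratic form of the Schur complement of the positive definite block
$\widehat A_{22}(x)$ in $\widehat A(x)$. That Schur complement and $f(x)$ are
both real symmetric, so they are equal. The identity extends from
$(0,\infty)^3$ by rationality.
\end{proof}

\section{The classes $\cB_d(\cU)$ and $\cP_d(\cU)$ for $d\ge4$}
\label{sec:four}

Let $s_1=z_1+z_2+z_3$, $s_2=z_1z_2+z_1z_3+z_2z_3$, and $s_3=z_1z_2z_3$. Put
\begin{gather*}
\alpha=\tfrac{10}{3}s_1^2+48s_2,\qquad\beta=s_1s_2+24s_3,\qquad\gamma=s_1s_3,\\
p=\gamma+z_4\beta,\qquad q=\beta+z_4\alpha,\qquad f_\circ=p/q.
\end{gather*}

\begin{thm}\label{thm:ex}
The function $f_\circ$ has these properties:
\begin{itemize}
\item[(a)] $f_\circ\in\bR\cP_4^{1\times1}$.
\item[(b)] $g_\circ(z_1,z_2,z_3)=f_\circ(z_1,z_2,z_3,1)$ is a Pick--Agler
function on $\bH^3$ and continues across $(0,\infty)^3$.
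\item[(c)] $f_\circ\notin\cB_4(\bC)$.
\end{itemize}
Consequently, all the equalities \eqref{eq:main} fail for $d\ge4$.
\end{thm}

The computations use the linear forms $(l_1,l_2,l_3,l_4)=(z_1,z_2,z_3,s_1/24)$,
the column $X$ with entries $X_i=1/l_i$, the sum $\ell=X_1+\cdots+X_4$, and the
matrix
\[
Q=\begin{bmatrix}
1&-2/3&-2/3&0\\-2/3&1&-2/3&0\\-2/3&-2/3&1&0\\0&0&0&1
\end{bmatrix}.
\]
This matrix is not positive semidefinite, since its quadratic form equals $-1$
at $(1,1,1,0)$. The functions $c_i=\gamma X_i$ are cubic forms, which we
collect in a column $c$. For $i\ne j$, the functions $y_{ij}=\gamma X_iX_j$ are
quadratic forms. Expanding, one finds
\begin{equation}\label{eq:abc}
\beta=\gamma\ell,\qquad\alpha=\gamma(\ell^2-X^\top QX),\qquad
\beta^2-\alpha\gamma=c^\top Qc.
\end{equation}

Parts (a) and (b) will follow from the next lemma.

\begin{lem}\label{lem:ker}
There are kernels $K_k(w,z)=\overline{K_k(z,w)}$ on $\bC^4$, polynomial in
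$\bar w$ and $z$, such that
\begin{equation}\label{eq:ker}
\overline{q(w)}\,p(z)=\sum_{k=1}^4z_kK_k(w,z).
\end{equation}
The kernels $K_1,K_2,K_3$ are positive, $K_1(z,z)>0$ when $z_2z_3z_4\ne0$, and
$K_4(z,z)\ge0$ for all $z$.
\end{lem}

\begin{proof}
A prime denotes evaluation at $z'=\bar w$. Put $\eta=QX$ and
\[
\xi_i=c_i(1+z_4\ell-z_4\eta_i)=c_i+z_4\sum_{j\ne i}(1-Q_{ij})y_{ij},\qquad
i=1,\ldots,4.
\]
By \eqref{eq:abc}, $q=\sum_i\xi_i$, and $p=l_i\xi_i+z_4\gamma\eta_i$ for each
$i$. Hence $q'p=\sum_il_i\xi_i'\xi_i+z_4\gamma\sum_i\eta_i\xi_i'$, where
\[
\sum_i\eta_i\xi_i'=\gamma'\Big(X^\top QX'
+z_4'\sum_iX_i'\,(X^\top QX'-\eta_i\eta_i')\Big).
\]
Since $Q_{ii}=1$, we have
\[
\gamma\gamma'X_i'\,(X^\top QX'-\eta_i\eta_i')=l_i\Gamma_i,\qquad
\Gamma_i:=\sum_{j,k\ne i}(Q_{jk}-Q_{ij}Q_{ik})\,y_{ij}'y_{ik}.
\]
Altogether,
\[
q'p=\sum_{i=1}^4l_i\,(\xi_i'\xi_i+z_4'z_4\Gamma_i)+z_4\,c^\top Qc'.
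\]
The cross product $\nu=(z_1,z_2,z_3)\times(z_1',z_2',z_3')$ satisfies
$z_1\nu_1+z_2\nu_2+z_3\nu_3=0$. So \eqref{eq:ker} holds with $K_4=c^\top Qc'$
and, for $k=1,2,3$,
\[
K_k=\xi_k'\xi_k+\tfrac1{24}\xi_4'\xi_4+z_4'z_4G_k,\qquad
G_k=\Gamma_k+\tfrac1{24}\Gamma_4+\nu_k(\nu_1+\nu_2+\nu_3).
\]
These polynomials have real coefficients and are symmetric in $z$ and $z'$,
so $K_k(w,z)=\overline{K_k(z,w)}$.

We show that $G_1$ is a positive kernel; the cases of $G_2$ and $G_3$ follow by
cyclic symmetry. Consider the five quadrics
\[
u_1=z_2z_3,\quad u_2=z_1z_3,\quad u_3=z_1z_2,\quad v_2=z_2s_1,\quad v_3=z_3s_1.
\]
Then $y_{i4}=24u_i$, $y_{12}=v_3$, and $y_{13}=v_2$. The squares $z_2^2$ and
$z_3^2$ are equal to $t_2:=v_2-u_1-u_3$ and $t_3:=v_3-u_1-u_2$. Each term of
$G_1$ is a symmetric bilinear form in the vector $(u_1,u_2,u_3,v_2,v_3)$ and
its primed copy. We list the associated quadratic forms, treating the five
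entries as independent variables. For $\nu_1^2$, $\nu_1\nu_2$, $\nu_1\nu_3$
they are
\[
2(t_2t_3-u_1^2),\qquad2(u_1u_2-u_3t_3),\qquad2(u_1u_3-u_2t_2).
\]
With $\sigma=u_1u_2+u_1u_3+u_2u_3$, the three terms of $G_1$ therefore give
\begin{align*}
\Gamma_1&:\quad\tfrac59(v_2^2+v_3^2)-\tfrac{20}9v_2v_3+576u_1^2,\\
\tfrac1{24}\Gamma_4&:\quad24(u_1^2+u_2^2+u_3^2)-32\sigma,\\
\nu_1(\nu_1+\nu_2+\nu_3)&:\quad
2v_2v_3-2v_2(u_1+2u_2)-2v_3(u_1+2u_3)+6\sigma.
\end{align*}
Substitute $v_2=a+b$, $v_3=a-b$, $u_2=r+\delta$, $u_3=r-\delta$. The sum
becomes
\begin{multline*}
\tfrac89a^2-4au_1-8ar+600u_1^2+22r^2-52u_1r
+\tfrac43b^2-8b\delta+74\delta^2\\
=\tfrac1{18}(4a-9u_1-18r)^2+\tfrac14(4r-35u_1)^2+\tfrac{1157}4u_1^2
+\tfrac43(b-3\delta)^2+62\delta^2.
\end{multline*}
Thus $G_1$ and $K_1$ are positive kernels, and
$K_1(z,z)\ge\frac{1157}4|z_2z_3z_4|^2$.

By continuity, it suffices to check $K_4(z,z)\ge0$ where $\gamma\ne0$. There
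$K_4(z,z)=|\gamma|^2X^*QX$, and
\[
X^*QX=\tfrac53\sum_{i=1}^3|X_i|^2-\tfrac23|X_1+X_2+X_3|^2+|X_4|^2.
\]
This is nonnegative if $X_1+X_2+X_3=0$. Otherwise multiply $z$ by a complex
number so that $X_1+X_2+X_3=1$. Then
\[
X^*QX=\tfrac53\sum_{i=1}^3\big|X_i-\tfrac13\big|^2-\tfrac19+|X_4|^2.
\]
If the sum is at least $\frac1{15}$, we are done. If it is smaller, then
$|X_i|>\frac13-\frac1{\sqrt{15}}>\frac1{14}$ for $i=1,2,3$. This gives
$|s_1|<42$, so $|X_4|^2>\frac{16}{49}>\frac19$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
(a): For $z\in\Pi^4$, Lemma \ref{lem:ker} gives
$\Re\big(\overline{q(z)}p(z)\big)>0$. Hence $q\ne0$ and $\Re f_\circ>0$ on
$\Pi^4$. The other conditions hold because $p$ and $q$ are real forms of
degrees $4$ and $3$.

(b): By \eqref{eq:ker} and the symmetry of the kernels,
\[
f_\circ(z)-\overline{f_\circ(w)}
=\sum_{k=1}^4(z_k-\bar w_k)\frac{K_k(w,z)}{\overline{q(w)}q(z)},\qquad
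w,z\in\Omega_4.
\]
For $z_4=w_4=1$ the fourth term vanishes, and we obtain \eqref{eq:PA}. The
continuation exists since $q>0$ on $(0,\infty)^4$.

(c): Suppose that $f_\circ\in\cB_4(\bC)$. By Theorem \ref{thm:BKV}, it has a
finite-dimensional representation \eqref{eq:lr}--\eqref{eq:pencil}. Put
$\Delta=\det A_{22}$ and $\psi=\col[1,-A_{22}^{-1}A_{21}]$. Differentiating
\eqref{eq:lr} gives $\partial f_\circ/\partial z_4=\psi^*A_4\psi$ at generic
real points. By \eqref{eq:abc},
\[
W:=c^\top Qc=q^2\,\partial f_\circ/\partial z_4.
\]
Write the entries of $qA_4^{1/2}\psi$ as $r_j/\Delta$ with polynomials $r_j$.
Then
\begin{equation}\label{eq:sos}
\sum_j|r_j(x)|^2=W(x)\Delta(x)^2,\qquad x\in\bR^4.
\end{equation}
Since $A_{22}(e)>0$, for real $x$ the polynomial $t\mapsto\Delta(x+te)$ has
only real roots. By \eqref{eq:sos}, it divides $r_j(x+te)$. Its leading
coefficient is the constant $\Delta(e)\ne0$, so the division can be carried out
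over the ring $\bC[x]$, and the remainder vanishes identically. Setting $t=0$
shows that $\Delta$ divides $r_j$. Hence $W$ is a sum of squares of real
polynomials. As $W$ is a sextic form in $z_1,z_2,z_3$, these polynomials are
cubic forms in $z_1,z_2,z_3$.

The four lines $l_i=0$ in the real projective plane meet in six distinct
points. Every $c_i$ vanishes at these points. So does $W$, and therefore so do
the cubics just found. Any cubic vanishing at the six points is a linear
combination of $c_1,\ldots,c_4$. Indeed, on the line $l_i=0$ it is a multiple
of $c_i$, while the other $c_j$ vanish there. Subtracting these four multiples
leaves a cubic that vanishes on four lines, hence is zero. We conclude that
$W=c^\top\widetilde Qc$ for a real matrix $\widetilde Q\ge0$.

The products $c_ic_j$, $i\le j$, are linearly independent. To see this,
restrict a linear relation to $l_i=0$; the coefficient of $c_i^2$ must vanish.
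The remaining products are $\gamma y_{ij}$, and $y_{ij}$ is the only one of the
six quadrics that is nonzero at the point $l_i=l_j=0$. Therefore
$Q=\widetilde Q\ge0$, a contradiction.

Finally, for $d\ge4$ consider $f_\circ(z_1,\ldots,z_4)I_\cU$. It lies in
$\cP_d(\cU)$, and in $\bR\cP_d^{n\times n}$ if $\cU=\bC^n$. Suppose it had a
representation \eqref{eq:lr}--\eqref{eq:pencil}. Setting
$z_5=\cdots=z_d=z_4$ and compressing $\cU$ to a one-dimensional subspace would
then contradict (c).
\end{proof}

\begin{rem}\label{rem:Vamos}
The shape of $f_\circ$ was suggested by the basis polynomial of the V\'amos
matroid. Wagner and Wei \cite{WW} proved that this polynomial is stable, and
Br\"and\'en \cite{Br} that no power of it has a definite determinantal
representation. Kummer, Plaumann, and Vinzant \cite{KPV} showed that one of its
Wronskians is not a sum of squares. The obstruction used in (c) is theirs, and
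a function with properties (a) and (c) can be derived from these results by
identifying variables in pairs. Our coefficients are chosen so that (b) holds
as well, which is what the next section requires.
\end{rem}

\section{Globally matrix monotone functions}\label{sec:mono}

\begin{thm}\label{thm:mono}
\begin{itemize}
\item[(a)] If a scalar Pick function on $\bH^2$ continues across an open
star-shaped set $E\subseteq\bR^2$, then it is globally matrix monotone on $E$.
\item[(b)] The rational Pick--Agler function $g_\circ$ of Theorem
\ref{thm:ex} is not globally matrix monotone on $(0,\infty)^3$.
\end{itemize}
Thus the McCarthy Champagne conjecture holds in $d$ variables if and only if
$d\le2$.
\end{thm}

Part (b) depends on the next lemma, which is a version of P\'alfia's Schur
complement representation of globally monotone functions \cite{Pa}. We prove
the form we need, using the dilation trick of \cite[Section 2]{Pa} and a cone
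separation of the kind used in \cite{Ag,AMY}.

\begin{lem}\label{lem:mono}
Let $f\in\cP_{d+1}(\bC)$. If $g=f(\cdot,1)$ is globally matrix monotone on
$(0,\infty)^d$, then $f\in\cB_{d+1}(\bC)$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of rational points of $(0,\infty)^d\times\{1\}$, and
fix $x^1,\ldots,x^m\in\Lambda$. Put $S_k=\diag[x_k^1,\ldots,x_k^m]$ and
$S=(S_1,\ldots,S_d)$. Note that $S_{d+1}=I$.

Suppose that $C^*S_kC<S_k$ for $k=1,\ldots,d+1$. Then $C$ is a contraction, so
it is the upper left block of a unitary matrix $U$ of size $2m$. For $k\le d$,
the upper left block of $U^*\diag[S_k,\varepsilon I]U$ is
$C^*S_kC+\varepsilon(I-C^*C)$. This is less than $S_k$ if $\varepsilon>0$ is
small. Hence, for large $t$,
\[
U^*\diag[S_k,\varepsilon I]U\le\diag[S_k,tI],\qquad k=1,\ldots,d.
\]
Both sides are commuting tuples. Apply $g$, compare upper left blocks, and use
$g\ge0$. This gives $C^*g(S)C\le g(S)$.

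Now let $Y$ be a matrix with $S_kY+Y^*S_k\ge0$ for $k=1,\ldots,d+1$. Given
$\delta>0$, the last paragraph applies to $C=I-r(Y+\delta I)$ for small $r>0$.
Differentiating at $r=0$ and letting $\delta\downarrow0$, we obtain
\begin{equation}\label{eq:dual}
g(S)Y+Y^*g(S)\ge0.
\end{equation}
The cone of matrices $\sum_{k=1}^{d+1}\Phi_kS_k$ with $\Phi_k\ge0$ is closed,
because the trace of such a sum controls every $\tr\Phi_k$. The functional
$\Psi\mapsto\Re\tr(\Psi Y)$ is nonnegative on this cone exactly when $Y$ is as
above. By \eqref{eq:dual} and separation, the cone contains
$\mathbf1\mathbf1^*g(S)$, where $\mathbf1$ is the column of ones. In other
words, $f(x^j)=\sum_kx_k^j(\Phi_k)_{ij}$ for all $i,j$.

Here $(\Phi_k)_{jj}\le f(x^j)/x_k^j$. A diagonal argument over the countable
set $\Lambda$ therefore gives positive kernels on $\Lambda$ with the same
property. Factoring them, we get a map
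$\phi\colon\Lambda\to\cX=\cX_1\oplus\cdots\oplus\cX_{d+1}$ such that
\[
\langle P(x)\phi(x),\phi(y)\rangle=f(x),\qquad x,y\in\Lambda.
\]
We finish as in \cite{K-V}. Let $\cH$ be the closed span of the vectors
$\phi(x)-\phi(e)$. Define $N\colon\bC\oplus\cH\to\cX$ by $N(u,v)=u\phi(e)+v$,
and put $A_k=N^*P_kN\ge0$. Then $A_{22}(e)=I$, so $A_{22}(z)$ is invertible on
$\Omega_{d+1}$. Moreover,
\[
A(x)\col[1,\phi(x)-\phi(e)]=N^*P(x)\phi(x)=\col[f(x),0],\qquad x\in\Lambda.
\]
So \eqref{eq:lr} holds on $\Lambda$. By homogeneity and analyticity, it holds
on $\Omega_{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
(a): Call the function $g$. We may assume that $E$ is star-shaped about $0$.
Apply Theorem \ref{thm:Pick} with $x^0=0$. Let $S$ and $\widetilde S$ be
commuting pairs of Hermitian matrices with joint spectra in $E$ and
$S_k\le\widetilde S_k$. Put
\[
\mathbf T=T\otimes I,\qquad\mathbf V=V\otimes I,\qquad
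Z=P_1\otimes S_1+P_2\otimes S_2.
\]
In a joint eigenbasis of $S$, with joint eigenvalues $x^j$, the operator
$I-r\mathbf TZ$ is the direct sum of the operators $I-TP(rx^j)$. It is
invertible for $0\le r\le1$, because $rx^j\in E$. The selfadjoint operators
$Y(r)=Z(I-r\mathbf TZ)^{-1}$ satisfy
\[
\dot Y=Y\mathbf TY,\qquad Y(0)=Z,\qquad g(S)=g(0)I+\mathbf V^*Y(1)\mathbf V.
\]
Define $\widetilde Z$ and $\widetilde Y$ in the same way from $\widetilde S$.

We use the classical comparison argument for Riccati equations. The difference
$\Psi=\widetilde Y-Y$ solves the linear equation
\[
\dot\Psi=\Psi R+R^*\Psi,\qquad R=\tfrac12\mathbf T(Y+\widetilde Y).
\]
By uniqueness, $\Psi(r)=\Gamma(r)^*\Psi(0)\Gamma(r)$, where
$\dot\Gamma=\Gamma R$ and $\Gamma(0)=I$. Since $\Psi(0)=\widetilde Z-Z\ge0$, we
get $\Psi(1)\ge0$. Hence $g(S)\le g(\widetilde S)$.

(b): Otherwise Lemma \ref{lem:mono} would give $f_\circ\in\cB_4(\bC)$, contrary
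to Theorem \ref{thm:ex}(c).

The cases $d=1$ and $d>3$ of the last assertion follow from (a) and (b) by
adding variables on which the function does not depend.
\end{proof}

\section{Some remarks}

\subsection{} Theorem \ref{thm:reg} does not extend to the tridisk, even for
rational inner functions that have unitary realizations. The derivations of
\eqref{eq:Pick} and of Theorem \ref{thm:B3} use the number of variables only
through Theorem \ref{thm:reg}. So a realization of that kind for the Cayley
transform of $g_\circ$ would put $f_\circ$ in $\cB_4(\bC)$.

\subsection{} In the theory of composites one imposes $f(e)=I$ and asks for a
pencil with $A_1+\cdots+A_d=I$. The functions so represented are called the
Milton class in \cite{SW}. By Theorem \ref{thm:B3}(2), for $d=3$ the conditions
\eqref{eq:P} and $f(e)=I$ suffice, and the proof of Theorem \ref{thm:rat} gives
finite matrices when $f$ is a rational matrix function. The function
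$f_\circ/f_\circ(e)$ shows that they do not suffice for $d=4$. We make no claim
about realizing such pencils by actual microstructures.

\subsection{} The sizes in Theorem \ref{thm:rat} are optimal over $\bC$. We
have not determined the least size of a real pencil in Theorem
\ref{thm:real}; it lies between $n+\deg q$ and $n+2\deg q$.

\begin{thebibliography}{BK-V}

\bibitem[Ag]{Ag} J. Agler, \emph{On the representation of certain holomorphic
functions defined on a polydisc}, Oper. Theory Adv. Appl. 48 (1990), 47--66.

\bibitem[AMY]{AMY} J. Agler, J. E. McCarthy, and N. J. Young, \emph{Operator
monotone functions and L\"owner functions of several variables}, Ann. of Math.
176 (2012), 1783--1826.

\bibitem[An]{An} T. And\^o, \emph{On a pair of commutative contractions}, Acta
Sci. Math. (Szeged) 24 (1963), 88--90.

\bibitem[BK-V]{BK-V} J. A. Ball and D. S. Kaliuzhnyi-Verbovetskyi,
\emph{Rational Cayley inner Herglotz--Agler functions: positive-kernel
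decompositions and transfer-function realizations}, Linear Algebra Appl. 456
(2014), 138--156.

\bibitem[BSV]{BSV} J. A. Ball, C. Sadosky, and V. Vinnikov, \emph{Scattering
systems with several evolutions and multidimensional input/state/output
systems}, Integral Equations Operator Theory 52 (2005), 323--393.

\bibitem[Be1]{Bes1} M. F. Bessmertny\u{\i}, \emph{On realizations of rational
matrix functions of several complex variables}, Oper. Theory Adv. Appl. 134
(2002), 157--185.

\bibitem[Be2]{Bes2} M. F. Bessmertny\u{\i}, \emph{Representation of rational
positive real functions of several variables by means of positive long
resolvent}, arXiv:2103.02541.

\bibitem[BK]{BK} K. Bickel and G. Knese, \emph{Canonical Agler decompositions
and transfer function realizations}, arXiv:1312.0177.

\bibitem[BPT]{BPT} K. Bickel, J. E. Pascoe, and R. Tully-Doyle, \emph{Analytic
continuation of concrete realizations and the McCarthy Champagne conjecture},
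arXiv:2009.14188.

\bibitem[Br]{Br} P. Br\"and\'en, \emph{Obstructions to determinantal
representability}, Adv. Math. 226 (2011), 1202--1212.

\bibitem[K-V]{K-V} D. S. Kalyuzhny\u{\i}-Verbovetzki\u{\i}, \emph{On the
Bessmertny\u{\i} class of homogeneous positive holomorphic functions of several
variables}, Oper. Theory Adv. Appl. 149 (2004), 255--289.

\bibitem[Kn]{Kn} G. Knese, \emph{Kummert's approach to realization on the
bidisk}, Indiana Univ. Math. J. 70 (2021); arXiv:1907.13191.

\bibitem[KPV]{KPV} M. Kummer, D. Plaumann, and C. Vinzant, \emph{Hyperbolic
polynomials, interlacers, and sums of squares}, Math. Program. 153 (2015),
223--245.

\bibitem[Ku]{Kum} A. Kummert, \emph{Synthesis of two-dimensional lossless
$m$-ports with prescribed scattering matrix}, Circuits Systems Signal Process.
8 (1989), 97--119.

\bibitem[Pa]{Pa} M. P\'alfia, \emph{Analytic lifts of operator concave
functions}, arXiv:2009.12515.

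\bibitem[PV]{PV} D. Plaumann and C. Vinzant, \emph{Determinantal
representations of hyperbolic plane curves: an elementary approach}, J.
Symbolic Comput. 57 (2013), 48--60.

\bibitem[SW]{SW} A. Stefan and A. Welters, \emph{Extension of the
Bessmertny\u{\i} realization theorem for rational functions of several complex
variables}, arXiv:2010.08088.

\bibitem[SF]{SF} B. Sz.-Nagy and C. Foia\c{s}, \emph{Harmonic Analysis of
Operators on Hilbert Space}, North-Holland, Amsterdam, 1970.

\bibitem[WW]{WW} D. G. Wagner and Y. Wei, \emph{A criterion for the half-plane
property}, Discrete Math. 309 (2009), 1385--1390.

\end{thebibliography}

\end{document}
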